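# The Goodwillie tower of a sphere is a minimal $Q$-resolution

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X$ be a $p$-local sphere of positive dimension, odd if $p$ is odd. We show that the Goodwillie tower of $X$ is a direct factor of the Tot tower of $Q^{\bullet+1}X$, and that the complementary factor has null transition maps. Thus from $E_2$ on, the Goodwillie spectral sequence is the unstable Adams spectral sequence based on the sphere spectrum. We also show that every connecting map between consecutive layers is a looped James–Hopf map. This proves the strong Goodwillie–Whitehead conjecture stated by Behrens, Kuhn's natural form of it, and Kuhn's conjecture that the delooped connecting maps form a complex after one looping.

## 1. Introduction

Fix a prime $p$. Let $\mathbb K=\mathbb C$, or let $\mathbb K=\mathbb R$ and $p=2$. Let $\mathcal J$ be the topological category of finite-dimensional $\mathbb K$-inner product spaces and isometric embeddings. Put
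$$X=X(V)=S^{\mathbb R\oplus V}_{(p)},\qquad V\in\mathcal J .$$
This covers all odd spheres at every prime, and all $S^n$ with $n\ge1$ at $p=2$.

We work in the $\infty$-categories $\mathcal C=\mathrm{Fun}(\mathcal J,\mathcal S_*)$ and $\mathcal D=\mathrm{Fun}(\mathcal J,\mathrm{Sp})$. So maps and homotopies are natural in $V$, and $[-,-]$ denotes homotopy classes of natural maps. We often omit $\Sigma^\infty$.

Write $Q=\Omega^\infty\Sigma^\infty$, $D_rZ=(Z^{\wedge r})_{h\Sigma_r}$, and $j_r\colon QZ\to QD_rZ$ for the James–Hopf map. For a group $G$ acting on a finite set $S$, write $X^S_G=(X^{\wedge S})_{hG}$. Let $\Delta_k=\mathbb F_p^k$ act on itself by translation, and put
$$U_k=X^{\Delta_k}_{\Delta_k},\qquad W_k=D_p^{\circ k}X .$$
Let $L_k$ be the Steinberg summand of $\Sigma^\infty U_k$.

By Arone–Mahowald [AM] and Arone–Dwyer [AD], the layer $\mathbb D_nX$ of the Goodwillie tower $\{P_nX\}$ of the identity vanishes unless $n=p^k$, and $\mathbb D_{p^k}X\simeq\Sigma^{-k}L_k$. The Goodwillie spectral sequence is that of the tower $\{P_{p^k}X\}_k$. Its $d_1$ is induced by the connecting maps
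$$\phi_k\colon\Omega^{\infty+k}L_k\longrightarrow\Omega^{\infty+k}L_{k+1}.$$

### Previous results

At $p=2$, Behrens [B1, Theorems 4.3.1 and 4.4.1] expressed the differentials leaving the $0$-line in terms of Hopf invariants, and propagated them using the EHP sequence. On higher lines he found the leading term of $d_1$ under an excess hypothesis [B1, Theorem 4.6.4]. Some $d_1$'s, which he called bizarre, were left unexplained. He also compared Goodwillie filtration with iterates of the map $P$, and showed that this comparison is not exact.

The *strong Goodwillie–Whitehead conjecture* [B1, Conjecture 4.6.1] says that, for $S^1$, $\phi_k$ is the $k$-fold looping of the James–Hopf map used by Kuhn in [K1]. Kuhn conjectured that this holds naturally in $V$ [B1, Remark 4.6.3].

The best further results I know are these.

- Arone, Dwyer and Lesh [ADL1] proved that $\phi_k$ has a natural $k$-fold delooping $s_k$.
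- Behrens [B2], for $p=2$, and Kuhn [K2], for all $p$, proved that the spectral sequence for $S^1$ collapses at $E_2$. They compare $s_k$ with the James–Hopf map in homology: on an associated graded in [B2], and on primitives up to a scalar in [K2].
- Kuhn proved that $\Omega s_k$ is unique, and conjectured that $\Omega s_{k+1}\circ\Omega s_k\simeq *$ [K2, Conjecture 1.11].
- Konovalov [Ko] computed the differentials in an algebraic analogue, for simplicial restricted Lie algebras.
- Nervo [N] constructed a calculus version of Gray's sequence and identified $\Omega P_{p^k}S^1$.

### New results

**Theorem A.** *There are cosimplicial objects $M$ in $\mathcal C$ and $A$ in $\mathcal D$, and an equivalence*
$$Q^{\bullet+1}X\simeq M\times\Omega^\infty A,$$
*with the following properties.*

1. *$M^s\simeq\prod_{k\le s}(\Omega^\infty L_k)^{\binom sk}$.*
2. *$\{\mathrm{Tot}_kM\}_k\simeq\{P_{p^k}X\}_k$ as towers under $X$.*
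3. *Every map $\mathrm{Tot}_kA\to\mathrm{Tot}_{k-1}A$ is null.*

*Consequently, from $E_2$ on, the Goodwillie spectral sequence is isomorphic to the Bousfield–Kan spectral sequence with $E_2^{k,t}=\pi^k\pi_tQ^{\bullet+1}X$. A map into $X$ is null in $P_{p^k}X$ if and only if it is null in $\mathrm{Tot}_kQ^{\bullet+1}X$.*

*For every connective $\mathbb E_1$-ring spectrum $R$, there is a map from the Goodwillie spectral sequence to the $R$-based unstable Adams spectral sequence of* [BCM]. *An element of Goodwillie filtration $p^k$ has $R$-Adams filtration at least $k$.*

In §2 we construct stable maps $\iota_k\colon L_k\to W_k$ and $\rho_k\colon W_k\to L_k$ with $\rho_k\iota_k=1$. Define
$$\delta_k\colon\ \Omega^\infty L_k\xrightarrow{\Omega^\infty\iota_k}QW_k\xrightarrow{\ j_p\ }QW_{k+1}\xrightarrow{\Omega^\infty\rho_{k+1}}\Omega^\infty L_{k+1}.$$

**Theorem B.** *There are natural equivalences $\mathbb D_{p^k}X\simeq\Sigma^{-k}L_k$ under which $\phi_k\simeq\Omega^k\delta_k$ for all $k\ge0$. Moreover $\Omega\delta_{k+1}\circ\Omega\delta_k\simeq *$.*

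This is an exact formula for $d_1$ on every line. For odd spheres the choice of splittings affects it only by units, as the next theorem shows. Recall that the bottom homotopy group of $L_k(0)$ lies in degree $b_k=2p^k-1-k$ and is $\mathbb Z/p$ for $k\ge1$ [K2, §1.1].

**Theorem C.** *Let $\mathbb K=\mathbb C$ and let $f\colon\Omega^\infty L_k\to\Omega^\infty L_{k+1}$ be any natural map. Then $\Omega f\simeq a\cdot\Omega\delta_k$ for some $a\in\mathbb Z_p$. For $k=0$ this holds without looping. The scalar $a$ is a unit if and only if $f(0)$ is nonzero on $\pi_{b_{k+1}}$.*

**Corollary D.** *Let $\mathbb K=\mathbb C$ and let $f_k\colon\Omega^\infty L_k\to\Omega^\infty L_{k+1}$, $k\geq0$, be natural maps.*

1. *$\Omega f_{k+1}\circ\Omega f_k\simeq *$. In particular,* [K2, Conjecture 1.11] *holds.*
2. *If each $f_k(0)$ is nonzero on $\pi_{b_{k+1}}$, then $\phi_k\simeq\Omega^kf_k$ for all $k$, after rescaling the identifications of the layers by units. This applies to Kuhn's James–Hopf maps. So the strong Goodwillie–Whitehead conjecture holds at every prime, naturally in $V$.*

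The rescaling is unavoidable, because $\phi_k$ depends on those identifications. Theorem A identifies the higher differentials with Bousfield–Kan differentials but does not evaluate them. For $\mathbb K=\mathbb R$ we claim the James–Hopf formula only for the splittings of §2.

The main external input is the Bredon cohomology theorem of Arone, Dwyer and Lesh [ADL2]. They announced there that it leads to new proofs of the theorems of Behrens and Kuhn. The use of the Segal conjecture in §5 follows [ADL1], and the decomposition of natural maps into Snaith components follows [K2].

## 2. The layers of $Q^{\bullet+1}X$

### Calculus

We use the following known facts.

**(G1)** For a reduced functor $F$ of pointed spaces there is a fibre sequence $P_nF\to P_{n-1}F\to\Omega^\infty\Sigma\mathbb D_nF$, functorial in $F$ [G, Lemma 2.2]. We call the second map the *classifying map*.

**(G2)** For connected $Z$ there is a natural Snaith splitting $\Sigma^\infty QZ\simeq\bigoplus_{r\ge1}D_rZ$. Its projections $\bar j_r$ are adjoint to the $j_r$. The first summand is split off by the unit and counit. The map $\bar j_r$ induces the standard identification of the $r$-th layer of $\Sigma^\infty Q$ with $D_r$. In particular, the diagonal followed by the counit, $\Sigma^\infty QZ\to Z^{\wedge r}$, restricts to the transfer on $D_rZ$. See [AhK] and [K2, §2.1].

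By iteration, $\Sigma^\infty Q^s$ is both the sum and the product of its layers on connected spaces. So the tower of $Q^{s+1}$ converges there and has null classifying maps.

**(G3)** We have $P_n\mathrm{Id}\simeq\mathrm{Tot}\,P_nQ^{\bullet+1}$, and likewise for $\mathbb D_n$ ([AK]; [AC, Theorem 0.3]).

**(G4)** The derivatives of $\Sigma^\infty\Omega^\infty$ form the commutative cooperad, and $\partial_*(\Sigma^\infty\Omega^\infty F)\simeq\mathrm{Com}\circ\partial_*F$ naturally in reduced spectrum-valued $F$. This identifies $\partial_*Q^{\bullet+1}$ with the cobar construction on $\mathrm{Com}$ [AK, AC]. Explicitly,
$$C_n:=\mathbb D_nQ^{\bullet+1}(X)\cong\mathrm{Map}_*(\Pi_n,\Sigma^\infty X^{\wedge n})_{h\Sigma_n}.$$
Here the non-basepoint $s$-simplices of $\Pi_n$ are the chains $\hat0=\lambda_0\le\dots\le\lambda_s=\hat1$ of partitions of an $n$-element set. We need this only as an isomorphism of cosimplicial objects in the homotopy category $h\mathcal D$.

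### The Steinberg module

Let $\mathrm{St}_k$ be the module of top-dimensional $\mathbb Z_{(p)}$-cycles in the Tits building of $\Delta_k$. Its elements are linear combinations of complete flags. It is projective, self-dual and absolutely irreducible over $\mathbb Q$, and $\mathrm{St}_k\cong\mathbb Z_{(p)}[GL_k]e_k$ for the Steinberg idempotent $e_k$. By definition $L_k=e_kU_k$, so
$$[Z,L_k]=\mathrm{Hom}_{GL_k}(\mathrm{St}_k,[Z,U_k]).$$

Let $n=p^k$. Call a $k$-simplex of $\Pi_n$ *regular* if all blocks of $\lambda_i$ have size $p^i$. The regular simplices form one orbit, with stabilizer $\Sigma_p^{\wr k}$. Restriction to this orbit is a map $\tau_k\colon C_n^k\to W_k$.

The cosets of a complete flag $F$ in $\Delta_k$ form a regular simplex fixed by $\Delta_k$. This gives a transfer $\mathrm{tr}_F\colon W_k\to U_k$. The homomorphism $\sum a_FF\mapsto\sum a_F\mathrm{tr}_F$ on $\mathrm{St}_k$ defines
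$$\rho_k\colon W_k\to L_k .$$
Each face operator separately annihilates $\mathrm{St}_k$, since different inner faces of a flag have different dimension types. Hence
$$\rho_k\tau_kd^i=0\quad\text{for all }i.\tag{2.1}$$

**Lemma 2.1.** *Let $K\le\Sigma_n$ and let $c\in\Sigma_n$ centralize $K$.*

*(a) If $c$ lies in the identity component of the centralizer of $K$ in $O(n)$, then $c$ acts as the identity on $X^n_K$.*

*(b) If $\mathbb K=\mathbb C$, then $c$ acts stably on $X^n_K$ as its equivariant degree on $S^{\mathbb R^n}$, which is a unit $\deg c$ of the Burnside ring of $K$. If $p$ is odd and $K$ is a $p$-group, then $\deg c=\mathrm{sgn}(c)$.*

*Proof.* The action of $\Sigma_n$ on $X^{\wedge n}$ extends naturally to $O(n)$. This gives (a).

For (b), write $X^{\wedge n}=S^{\mathbb R^n}_{(p)}\wedge S^{V\otimes\mathbb C^n}$. On the second factor $c$ acts through the centralizer of $K$ in $\mathrm U(n)$, which is connected. For a $p$-group, the marks of a unit of the Burnside ring are $\pm1$ and are congruent modulo $p$. For odd $p$ they are therefore all equal. ∎

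Write $NC$ for the normalized cochain complex of a cosimplicial object $C$ in the idempotent complete additive category $h\mathcal D$. Call $C$ *acyclic* if $NC$ is contractible.

**Proposition 2.2.** *If $n$ is not a power of $p$, then $C_n$ is acyclic. If $n=p^k$, then $\rho_k\tau_k$ is a chain homotopy equivalence from $NC_n$ to $L_k$ placed in degree $k$.*

*Proof.* The case $n=1$ is trivial. For $n\geq2$, $\Pi_n$ is the suspension of the complex $\mathcal P_n^\diamond$ of [ADL2]. Theorem 1.1 of [ADL2] concerns a $\mathbb Z_{(p)}$-Mackey functor $\mathcal M$ for $\Sigma_n$ satisfying the following conditions. In (ii) and (iii), $K$ ranges over the elementary abelian $p$-subgroups that act freely and non-transitively.

- (i) $\mathcal M$ is projective relative to $p$-subgroups.
- (ii) The kernel of $C_{\Sigma_n}(K)\to\pi_0C_{GL_n\mathbb R}(K)$ acts trivially on $\mathcal M(\Sigma_n/K)$.
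- (iii) If $p$ is odd, the odd involutions in $C_{\Sigma_n}(K)$ act on $\mathcal M(\Sigma_n/K)$ by $-1$.

It states that the reduced Bredon cohomology of $\Pi_n$ vanishes unless $n=p^k$. For $n=p^k$, restriction identifies it with the reduced $GL_k$-Borel cohomology of the subcomplex of flags, with coefficients in $\mathcal M(\Sigma_n/\Delta_k)$. That subcomplex has reduced homology $\mathrm{St}_k$, in degree $k$. Since $\mathrm{St}_k$ is projective, the cohomology is concentrated in degree $k$. Evaluation on cycles identifies it with $\mathrm{Hom}_{GL_k}(\mathrm{St}_k,\mathcal M(\Sigma_n/\Delta_k))$.

For $Z\in\mathcal D$, take $\mathcal M(T)=[Z,(T_+\wedge X^{\wedge n})_{h\Sigma_n}]$. For a Sylow subgroup $P$, the transfer followed by the projection $\Sigma^\infty(\Sigma_n/P)_+\to S^0$ is a $p$-local equivalence of Borel spectra. This gives (i). Lemma 2.1 gives (ii) and (iii).

The Bredon cochain complex is $[Z,NC_n]$, and evaluation on cycles is induced by $\rho_k\tau_k$. So the mapping cone (or $NC_n$ itself, if $n$ is not a power of $p$) is a bounded complex that is exact under every $[Z,-]$. Such a complex is contractible: construct the contraction from the top degree downward. ∎

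Choose any cocycle $\gamma_k\colon L_k\to N^kC_{p^k}$ with $\rho_k\tau_k\gamma_k=1$, and set $\iota_k=\tau_k\gamma_k$.

## 3. Cosimplicial spectra

By the stable Dold–Kan correspondence (dual to [Lu, §1.2.4]), $C\mapsto\{\mathrm{Tot}_sC\}$ is an equivalence from cosimplicial objects of $\mathcal D$ to towers. There are natural fibre sequences
$$\Sigma^{-s}N^sC\to\mathrm{Tot}_sC\to\mathrm{Tot}_{s-1}C .$$
Their connecting maps give the differential of $NC$, up to sign. Also $C^s$ is naturally the sum over $j$ of $\binom sj$ copies of $N^jC$. A map is *levelwise null* if it is null on every $C^s$, or equivalently on every $N^sC$.

For $L\in\mathcal D$ we define two cosimplicial objects by their towers.

- $L[k]$ has tower $0$ below position $k$, and constant with value $\Sigma^{-k}L$ from position $k$ on. Its normalized complex is $L$ in degree $k$.
- $L\langle k\rangle$ has tower $\Sigma^{-k}L$ at position $k$ and $0$ elsewhere. Its normalized complex is $L\xrightarrow{\pm1}L$ in degrees $k$ and $k+1$.

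There is a cofibre sequence
$$L[k+1]\to L\langle k\rangle\to L[k]\xrightarrow{\ \beta\ }\Sigma L[k+1],\tag{3.1}$$
and $\mathrm{Tot}\,\beta$ is an equivalence. Computing maps of towers gives
$$[C,L[k]]=[\mathrm{Tot}_kC,\Sigma^{-k}L],\quad [C,L\langle k\rangle]=[N^{k+1}C,L],\quad[L\langle k\rangle,C]=[L,N^kC].\tag{3.2}$$
The last two bijections are obtained by applying $N^{k+1}$ and $N^k$ respectively.

**Lemma 3.1.** *(a) If $[Z,NC]$ is exact in degrees $<k$ for every $Z$, then $\mathrm{Tot}_sC\to\mathrm{Tot}_{s-1}C$ is null for $s\le k$.*

*(b) A levelwise null map into or out of an acyclic object is null.*

*Proof.* (a) The case $s=0$ is trivial. Suppose the claim holds for some $s<k$. Then $t\colon\mathrm{Tot}_{s+1}C\to\mathrm{Tot}_sC$ lifts to $\Sigma^{-s}N^sC$. The lift is a cocycle, hence a coboundary. So it factors through $\Sigma^{-1}\mathrm{Tot}_{s-1}C$, and $t=0$.

(b) By (a), the tower of an acyclic object has null transition maps. The object is therefore of the form $\bigoplus_sB_s\langle s\rangle\simeq\prod_sB_s\langle s\rangle$. Now apply (3.2). ∎

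**Lemma 3.2.** *We have $C_n\simeq H_n\oplus A_n$ with $A_n$ acyclic, where $H_{p^k}=L_k[k]$ and $H_n=0$ for other $n$. On $N^k$, the inclusion and projection of $H_{p^k}$ induce $\gamma_k$ and $\rho_k\tau_k$.*

*Proof.* We may assume $n=p^k$ with $k\ge1$. By Proposition 2.2 and Lemma 3.1(a), the map $\Sigma^{1-k}N^{k-1}C_n\to\mathrm{Tot}_{k-1}C_n$ is a split epimorphism. Since $\rho_k\tau_k$ kills coboundaries, it extends to a map $\mathrm{Tot}_kC_n\to\Sigma^{-k}L_k$. By (3.2) this is a map $C_n\to L_k[k]$.

This map is a levelwise split epimorphism, and its fibre $A_n$ is acyclic. The connecting map $L_k[k]\to\Sigma A_n$ is levelwise null, hence null. So there is a section.

The cocycle induced by the section differs from $\gamma_k$ by $dx$ for some $x\colon L_k\to N^{k-1}A_n$. Correct the section by the composite $L_k[k]\to L_k\langle k-1\rangle\to A_n$ determined by $\pm x$. ∎

## 4. Proof of Theorem A

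Put $Y=Q^{\bullet+1}X$, $Y_n=P_nQ^{\bullet+1}(X)$ and $A_{\le n}=\bigoplus_{i\le n}A_i$. We construct inductively fibre sequences
$$M_n\to M_{n-1}\xrightarrow{\ \kappa_n\ }\Omega^\infty\Sigma H_n\tag{4.1}$$
with $\kappa_n$ levelwise null. At the same time we identify the fibre sequence $Y_n\to Y_{n-1}\to\Omega^\infty\Sigma C_n$ of (G1) with the product of (4.1) and the trivial fibre sequence
$$\Omega^\infty A_{\le n}\to\Omega^\infty A_{\le n-1}\xrightarrow{\ *\ }\Omega^\infty\Sigma A_n .$$

Start with $M_0=*$. Suppose that $Y_{n-1}\simeq M_{n-1}\times\Omega^\infty A_{\le n-1}$. The inclusion and projection of the first factor give a splitting
$$\Sigma^\infty Y_{n-1}\simeq\Sigma^\infty M_{n-1}\oplus B .$$

*The object $B$ is acyclic.* The ordinary Dold–Kan correspondence matches chain homotopy with cosimplicial homotopy. So in $h\mathcal D$ the identity of $A_{\le n-1}$ is cosimplicially homotopic to zero. A cosimplicial homotopy is a family of maps $h_\alpha$ on level $s$, indexed by $\alpha\colon[s]\to[1]$, satisfying $h_\alpha\theta_*=\theta_*h_{\alpha\theta}$. Such families are preserved by any functor applied levelwise, and by taking the product with a fixed cosimplicial object. Apply $\Omega^\infty$, then $M_{n-1}\times-$, then $\Sigma^\infty$. We find that the identity of $N\Sigma^\infty Y_{n-1}$ is chain homotopic to the projection onto $N\Sigma^\infty M_{n-1}$. So $NB$ is contractible.

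The classifying map of $Y_n$ is adjoint to a map
$$\Sigma^\infty M_{n-1}\oplus B\longrightarrow\Sigma H_n\oplus\Sigma A_n .$$
It is levelwise null by (G2). By Lemma 3.1(b), the three matrix entries involving $B$ or $A_n$ are null. Let $\kappa_n$ be the adjoint of the remaining entry. The classifying map is then homotopic to $\kappa_n\times *$. Taking fibres completes the induction.

Set $M=\lim M_n$ and $A=\prod A_n$. Then $Y\simeq\lim Y_n\simeq M\times\Omega^\infty A$. Property (1) holds because each $\kappa_n$ is levelwise null. Property (3) holds by Lemma 3.1(a), because $A$ is acyclic.

For (2), consider the maps of towers under $X$
$$\mathrm{Tot}_kM\longrightarrow\mathrm{Tot}_kM_{p^k}\longleftarrow\mathrm{Tot}\,M_{p^k}\longleftarrow\mathrm{Tot}\,Y_{p^k}\longleftarrow P_{p^k}X .$$
Each is an equivalence:

- the first by (4.1), since $\mathrm{Tot}_kL_j[j]=0$ for $j>k$;
- the second by (4.1), since $\mathrm{Tot}\,L_j[j]=\mathrm{Tot}_kL_j[j]$ for $j\le k$;
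- the third since $\mathrm{Tot}\,A_{\le p^k}=0$;
- the fourth by (G3).

We have obtained a splitting of towers
$$\mathrm{Tot}_kQ^{\bullet+1}X\simeq P_{p^k}X\times\Omega^\infty\mathrm{Tot}_kA .$$
The spectra $\mathrm{Tot}_kA$ are connected, since $N^sC_n$ is $n$-connective and vanishes for $n\le s$. Their tower has null transition maps, so its homotopy spectral sequence has $E_2=0$. The map from $X$ to this tower factors through $\Omega^\infty\mathrm{Tot}\,A\simeq *$. The statements about $E_2$ and about maps into $X$ follow.

Finally, the map of monads $Q\to\Omega^\infty(R\wedge\Sigma^\infty-)$ induces a map of Tot towers under $X$. Restrict it to the factor $\{P_{p^k}X\}$. ∎

## 5. Natural maps between extended powers

We use the following fact from orthogonal and unitary calculus ([W, Proposition 1.2 and Example 5.7]; see also [ADL1]). The functor $\Sigma^\infty S^{V\otimes\mathbb K^m}$ is compact in $\mathcal D$, and the evident map
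$$\Sigma^\infty\mathcal J(\mathbb K^m,\mathbb K^n)_+\longrightarrow\mathrm{map}_{\mathcal D}(\Sigma^\infty S^{V\otimes\mathbb K^m},\Sigma^\infty S^{V\otimes\mathbb K^n})$$
is an equivalence. For finite groups $G$ and $H$ acting on finite sets $S$ and $T$, it follows that
$$\mathrm{map}_{\mathcal D}(X^S_G,X^T_H)\simeq\big((\Theta_{hH})_{(p)}\big)^{hG},\qquad\Theta=\Sigma^\infty\mathcal J(\mathbb K^S,\mathbb K^T)_+\wedge S^{\mathbb R^T-\mathbb R^S}.\tag{5.1}$$
The same formula holds with $X^T_H$ and $\Theta_{hH}$ both $p$-completed. In particular,
$$[X^S_G,X^T_H]=0\quad\text{if }|S|>|T|.\tag{5.2}$$

**Lemma 5.1.** *Let $G$ be a finite $p$-group, $H$ a finite abelian $p$-group, and $\Theta$ a finite genuine $(G\times H)$-spectrum. Suppose that the geometric fixed points $\Phi^\Lambda\Theta$ are $0$-connected whenever $\Lambda\cap H=1$. Then $\big((\Theta_{hH})^\wedge_p\big)^{hG}$ is $0$-connected.*

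*Proof.* Let $\mathcal F$ be the family of subgroups $\Lambda$ with $\Lambda\cap H=1$. Put $\Theta/\!/H=(E\mathcal F_+\wedge\Theta)^H$. This is a genuine $G$-spectrum with underlying Borel spectrum $\Theta_{hH}$.

Call a $G$-spectrum $B$ *good* if $B^G\to B^{hG}$ is a mod $p$ equivalence. Carlsson's theorem [C] says that finite genuine spectra for a finite $p$-group have this property. Applied to $G\times H$ and to $H$, it shows that $\Theta^H$ is good.

Filter $\Theta$ by isotropy according to the subgroup $\Lambda\cap H$. This gives a finite filtration of $\Theta^H$ with quotients $(\Phi^I\Theta)/\!/(H/I)$, one for each $I\le H$. We deduce, by induction on $|H|$, that $\Theta/\!/H$ is good for every finite $\Theta$. Indeed, the quotients with $I\neq1$ are good by induction, so the remaining one is good.

Finally, $(\Theta/\!/H)^G$ has a finite filtration with quotients $(\Phi^\Lambda\Theta)_{hW\Lambda}$, where $\Lambda\in\mathcal F$ and $W\Lambda$ is its Weyl group. It is therefore $0$-connected, and so is its $p$-completion. ∎

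For $k\ge2$ the spectrum $L_k$ has finite homotopy groups. This is because $\mathrm{St}_k\otimes\mathbb Q$ is irreducible of dimension $>1$, while $\widetilde H_*(U_k;\mathbb Q)$ has dimension at most $1$. For $\mathbb K=\mathbb C$, the spectrum $L_1\simeq D_pX$ also has finite homotopy groups. In these cases $L_k$ is $p$-complete, and is a retract of $(U_k)^\wedge_p$.

**Proposition 5.2.** *We have $[D_rU_k,L_{k+1}]=0$ for $r\ne p$. Hence $h\mapsto\Omega^\infty h\circ j_p$ is a bijection*
$$[D_pU_k,L_{k+1}]\cong[QU_k,\Omega^\infty L_{k+1}].$$

*Proof.* For $r>p$ use (5.2). For $r<p$, the spectrum $D_rU_k$ is a retract of $U_k^{\wedge r}=X^S_G$, where $G=\Delta_k^r$ and $S$ is the disjoint union of $r$ copies of $\Delta_k$. Take $T=H=\Delta_{k+1}$ in (5.1). If $k=0$, then $G$ is trivial and $\Theta_{hH}$ is $0$-connected. If $k\geq1$, it suffices to check the hypothesis of Lemma 5.1.

A subgroup $\Lambda$ with $\Lambda\cap H=1$ is the graph of a homomorphism $\varphi\colon K\to H$ with $K\le G$. We have
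$$\Phi^\Lambda\Theta=\Sigma^\infty\mathcal J(\mathbb K^S,\mathbb K^T)^K_+\wedge S^{|T/K|-|S/K|}.$$
Suppose that the fixed space is nonempty. Then $|S/K|\le|T/K|$. Also $\varphi$ is injective, because $K$ acts faithfully on $S$. So $|T/K|=p^{k+1}/|K|$.

If $r=1$, then $|S/K|=p^k/|K|$. If $1<r<p$, then $|S/K|$ is a sum of $r$ powers of $p$, so it is congruent to $r\not\equiv1$ modulo $p-1$. In both cases $|S/K|\ne|T/K|$. Hence $\Phi^\Lambda\Theta$ is $0$-connected.

The last statement follows from the Snaith splitting. ∎

**Corollary 5.3.** *A map $\Sigma^\infty\Omega^\infty L_k\to L_{k+1}$ is null if it factors through a finite sum of objects $X^T_H$ with $|T|<p^{k+1}$.*

*Proof.* The source is a retract of $\bigoplus_rD_rU_k$. The component with $r=p$ vanishes by (5.2). The others vanish by Proposition 5.2. ∎

## 6. Proof of Theorem B

Let $Z\in\mathcal C$ be a suspension. The fibrations (4.1) are levelwise trivial, so they give short exact sequences of cosimplicial abelian groups
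$$0\to[Z,\Omega^\infty H_n]\to[Z,M_n]\to[Z,M_{n-1}]\to0 .$$
Normalization is exact. Hence the fibre inclusion $\Omega^\infty L_k\to M^k_{p^k}\simeq M^k$ identifies $[Z,\Omega^\infty L_k]$ with $N^k[Z,M]$.

**Proposition 6.1.** *Under this identification, the differential $\partial$ of $N[Z,M]$ is induced by $\delta_k$.*

*Proof.* Let $\ell_k\colon\Omega^\infty L_k\to M^k\to Y^k$ be the composite inclusion. Then
$$\ell_{k+1}\partial x=\sum_{i=0}^{k+1}(-1)^id^i\ell_kx,\tag{6.1}$$
where $d^i=Q^i\eta Q^{k+1-i}$ and $\eta$ is the unit.

Define transformations $\theta_k\colon\Sigma^\infty Q^k\to\Sigma^\infty D_p^{\circ k}$ of functors on pointed spaces by
$$\theta_0=1,\qquad\theta_{k+1}=\bar j_p\circ\Sigma^\infty\Omega^\infty\theta_k .$$
By (G2), (G4) and induction, $\theta_k$ induces on derivatives the projection of $\mathrm{Com}^{\circ k}$ onto the part in which every operation has arity $p$. That is, $\mathbb D_{p^k}\theta_k=\tau_k$.

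The target of $\Omega^\infty\theta_k$ is $p^k$-homogeneous, so $\Omega^\infty\theta_k$ factors through $Y^k_{p^k}$. By construction, $\ell_k$ followed by $Y^k\to Y^k_{p^k}$ is $\Omega^\infty\gamma_k$ followed by the inclusion of the layer. Therefore
$$\Omega^\infty\theta_k\circ\ell_k=\Omega^\infty(\tau_k\gamma_k)=\Omega^\infty\iota_k .$$

Put $u=\Omega^\infty(\rho_{k+1}\theta_{k+1})\colon Y^{k+1}\to\Omega^\infty L_{k+1}$. Then $u\ell_{k+1}=1$, and
$$ud^0\ell_k=\Omega^\infty\rho_{k+1}\circ j_p\circ\Omega^\infty\theta_k\circ\ell_k=\delta_k .$$

For $i\ge1$ we have $ud^i=\Omega^\infty w$, where
$$w=\rho_{k+1}\theta_{k+1}\circ\Sigma^\infty d^{i-1}\colon\ \Sigma^\infty Q^kX\simeq\bigoplus_jC_j^k\longrightarrow L_{k+1}.$$
The map $w$ vanishes on the summands with $j>p^{k+1}$, by (5.2). On the summand with $j=p^{k+1}$ it is $\rho_{k+1}\tau_{k+1}d^i$, which is zero by (2.1). So $w$ factors through $\bigoplus_{j<p^{k+1}}C^k_j$. By Corollary 5.3, $ud^i\ell_k$ is null.

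Applying $u$ to (6.1) now gives $\partial x=\delta_kx$. ∎

*Proof of Theorem B.* Take $Z=\Sigma\Omega^{\infty+1}L_k$ and apply $\partial^2=0$ to the counit $Z\to\Omega^\infty L_k$. This gives $\Omega\delta_{k+1}\circ\Omega\delta_k\simeq *$.

Identify $\mathbb D_{p^k}X=\mathrm{Tot}\,C_{p^k}$ with $\mathrm{Tot}\,L_k[k]=\Sigma^{-k}L_k$ by Lemma 3.2. By §4, the map $\phi_k$ is the totalization of
$$\kappa\colon\ \Omega^\infty L_k[k]\to M_{p^k}=M_{p^{k+1}-1}\to\Omega^\infty\Sigma L_{k+1}[k+1].$$
This map is levelwise null, and $\Sigma L_{k+1}\langle k\rangle$ is acyclic. Apply Lemma 3.1(b) and (3.1) to the adjoint of $\kappa$. We obtain a factorization
$$\kappa=\Omega^\infty\beta\circ\sigma,\qquad\sigma\colon\Omega^\infty L_k[k]\to\Omega^\infty L_{k+1}[k].$$
The source and target of $\sigma$ are contractible below level $k$ and satisfy $\mathrm{Tot}=\mathrm{Tot}_k$. For such an object, $\mathrm{Tot}$ is naturally $\Omega^k$ of level $k$. Hence $\phi_k=\pm\Omega^k\sigma^k$, where $\sigma^k$ is the map on level $k$.

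Let $F$ be the fibre of $\kappa$. The complex $N[Z,F]$ is the subquotient of $N[Z,M]$ in degrees $k$ and $k+1$. The factorization of $\kappa$ gives a map $F\to\Omega^\infty L_{k+1}\langle k\rangle$. On normalized complexes, this map is $\sigma^k_*$ in degree $k$ and the identity in degree $k+1$. So $\partial=\pm\sigma^k_*$.

By Proposition 6.1 and the Yoneda lemma, $\Omega\sigma^k=\pm\Omega\delta_k$. Thus $\phi_k=\pm\Omega^k\delta_k$ for $k\ge1$.

For $k=0$, (G2) identifies $\mathrm{Tot}_1Q^{\bullet+1}$ with the fibre of $(j_r)\colon Q\to\prod_{r\ge2}QD_r$ on connected spaces. So we have a transformation $\mathrm{Id}\to\mathrm{fib}(j_p)$. On $p$-th layers it is $\mathrm{Tot}\,C_p\to\mathrm{Tot}_1C_p=\Sigma^{-1}W_1$, whose composite with $\rho_1$ is our identification of $\mathbb D_pX$. Naturality of classifying maps gives $\phi_0=\pm\delta_0$.

Loop maps commute with $-1$. So the signs can be absorbed, one at a time, into the identifications of the layers with $k\ge1$. ∎

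**Corollary 6.2.** *At $V=0$, for every space $Z$ that is a suspension, the sequence*
$$0\to[Z,S^1_{(p)}]\to[Z,\Omega^\infty L_0(0)]\xrightarrow{\delta_0}[Z,\Omega^\infty L_1(0)]\xrightarrow{\delta_1}\cdots$$
*is exact.*

*Proof.* Regard $Z$ as a constant functor. By Theorem A and Proposition 6.1, the unaugmented complex has the same cohomology as $[Z,Q^{\bullet+1}S^1_{(p)}]$. Since $S^1_{(p)}$ is an infinite loop space, its $Q$-resolution has an extra codegeneracy. ∎

This removes the dimension hypothesis from [K2, Theorem 1.10].

## 7. Proofs of Theorem C and Corollary D

Let $\mathbb K=\mathbb C$ and $n=p^{k+1}$. Abbreviate $\Delta=\Delta_{k+1}$, $U=U_{k+1}$, $L=L_{k+1}$ and $\mathrm{St}=\mathrm{St}_{k+1}$. For $K\le\Sigma_n$ write $X_K=X^n_K$. We write $\mathrm{tr}_K$ for a transfer with target $X_K$, and $\mathrm{pr}_K\colon X_K\to U$ for the projection when $K\le\Delta$.

Regard $\mathrm{St}$ as a right module by $zg=g^{-1}z$. Self-duality gives $\mathrm{St}\cong e_{k+1}\mathbb Z_{(p)}[GL_{k+1}]$. We therefore have maps $q_z\colon U\to L$, linear in $z\in\mathrm{St}$, with $q_z\circ g=q_{zg}$. One of them is a retraction.

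We use two standard consequences of the Solomon–Tits basis of $\mathrm{St}$, which consists of the apartments containing a fixed flag.

**(S1)** For any subspace $K$, the module $\mathrm{St}$ is spanned by the apartment classes $[v_0,\dots,v_k]$ of bases that contain a basis of $K$.

**(S2)** For a hyperplane $K$, let $R_K$ be the group of automorphisms of $\Delta$ that are the identity on $K$ and on $\Delta/K$. Keeping only the flags through $K$ defines a map $\partial_K\colon\mathrm{St}\to\mathrm{St}(K)$. It identifies $\mathrm{St}(K)$ with the $R_K$-coinvariants.

**Lemma 7.1.** *For a $p$-subgroup $G\le\Sigma_n$, the $\mathbb Z_p$-module $[X_G,L]$ is spanned by the composites*
$$X_G\xrightarrow{\mathrm{tr}_K}X_K\xrightarrow{\ s\ }U\xrightarrow{q_z}L,$$
*where $K\le G$, $s\in\Sigma_n$ and $sKs^{-1}\le\Delta$.*

*Proof.* In (5.1) take $H=\Delta$, so that $\Theta=\Sigma^\infty\mathrm U(n)_+\wedge S^{\mathbb R^T-\mathbb R^S}$ with $|S|=|T|=n$. Let $\Theta_0$ be obtained by replacing $\mathrm U(n)$ with $\Sigma_n$.

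Let $\Lambda$ be the graph of $\varphi\colon K\to\Delta$, and suppose that $\mathrm U(n)^\Lambda$ is nonempty. It is then homeomorphic to a product of unitary groups, so it is connected. Also $\varphi$ is injective, so $K$ acts freely on $T$. By comparing characters, $K$ acts freely on $S$. Hence $\Sigma_n^\Lambda$ is nonempty and $|S/K|=|T/K|$.

Thus $\Theta/\Theta_0$ satisfies the hypothesis of Lemma 5.1. Since $(\Theta_0)_{h\Delta}\simeq\Sigma^\infty(\Delta\backslash\Sigma_n)_+$, we obtain a surjection
$$\pi_0\Big(\big(\Sigma^\infty(\Delta\backslash\Sigma_n)_+\big)^\wedge_p\Big)^{hG}\longrightarrow[X_G,U^\wedge_p].$$
By Carlsson's theorem and the tom Dieck splitting, the source is spanned by transfers of $K$-fixed cosets $\Delta s$. These map to $s\circ\mathrm{tr}_K$. Compose with the retraction onto $L$. ∎

**Lemma 7.2.** *The $\mathbb Z_p$-module $[U,L]$ is spanned by the $q_z$.*

*Proof.* Apply Lemma 7.1 with $G=\Delta$. Write $s=gc$, where $g\in GL_{k+1}$ and $c$ centralizes $K$. By Lemma 2.1(b), $q_z\circ s\circ\mathrm{tr}_K$ is a linear combination of maps $q_{zg}\mathrm{pr}_{K'}\mathrm{tr}_{K'}$ with $K'\le K$. So it suffices to prove
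$$q_z\,\mathrm{pr}_K\,\mathrm{tr}_K=0\quad\text{for all }z\text{ and all proper subspaces }K.\tag{7.1}$$

*The case of odd $p$.* Let $K$ be a hyperplane and let $z=[v_0,\dots,v_k]$ with $K=\langle v_1,\dots,v_k\rangle$. Let $g$ fix $K$ pointwise and multiply $v_0$ by a primitive root. Then $zg=z$, and $g$ is an odd permutation centralizing $K$. By Lemma 2.1(b), $q_z\mathrm{pr}_K=-q_z\mathrm{pr}_K$. By (S1), $q_z\mathrm{pr}_K=0$ for all $z$. Every proper subspace lies in a hyperplane, so (7.1) follows.

*The case $p=2$.* First let $K=\langle v_2,\dots,v_k\rangle$ have codimension two, and let $z=[v_0,\dots,v_k]$. Let $g$ fix $K$ pointwise and permute $v_0,v_1,v_0+v_1$ cyclically. Then $z+zg+zg^2=0$. Units of a Burnside ring have square $1$, so $\deg g=1$. Hence $3q_z\mathrm{pr}_K=0$. By (S1),
$$q_z\mathrm{pr}_K=0\quad\text{for all }z\text{ and all }K\text{ of codimension}\ge2.\tag{7.2}$$

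Now let $K$ be a hyperplane. An element $g\in R_K$ acts trivially on $\Delta/K$. So $\deg g-1$ is a combination of orbits $K/K'$ with $K'$ proper in $K$. By (7.2), $q_{zg}\mathrm{pr}_K=q_z\mathrm{pr}_K$. By (S2),
$$q_z\mathrm{pr}_K=0\quad\text{whenever }\partial_Kz=0.\tag{7.3}$$

Take $z=[v_0,\dots,v_k]$ with $K=\langle v_1,\dots,v_k\rangle$. Translation by $v_0$ acts as the identity on the homotopy orbits $U$. Decompose $\mathbb R^\Delta$ into characters. Lemma 2.1(b) shows that this translation also acts as
$$\prod_{H\not\ni v_0}\big(1-[\Delta/H]\big),$$
where $H$ runs over hyperplanes. Compose with $q_z$ and expand. By (7.2), products of two or more orbits contribute nothing. So
$$\sum_{H\not\ni v_0}q_z\,\mathrm{pr}_H\,\mathrm{tr}_H=0 .$$
The only hyperplane of the apartment $z$ that does not contain $v_0$ is $K$. By (7.3), all other terms vanish. By (S1), this proves (7.1). ∎

*Proof of Theorem C.* Write $\Delta=\mathbb F_p\times\Delta_k$. Then $D_pU_k=X_\Gamma$, where $\Gamma=B\rtimes\Sigma_p$ and $B=\Delta_k^p$. The Sylow subgroup $G=B\rtimes C_p$ contains $\Delta$.

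An elementary abelian subgroup of $G$ either lies in $B$ or is conjugate into $\Delta$. Indeed, an element of order $p$ outside $B$ is conjugate to a generator of $C_p$, and the centralizer of that generator in $G$ is $\Delta$. The transfer $X_\Gamma\to X_G$ is a split monomorphism. So by Lemmas 7.1 and 7.2, every $h\in[D_pU_k,L]$ has the form
$$h=q_z\circ\mathrm{tr}_\Delta+h'\circ\mathrm{tr}_B,\qquad z\in\mathbb Z_p\otimes\mathrm{St},\quad h'\in[U_k^{\wedge p},L].$$

By Proposition 5.2 and (G2), the map $\Omega^\infty(h'\mathrm{tr}_B)\circ j_p$ is homotopic to
$$QU_k\to(QU_k)^{\wedge p}\to Q(U_k^{\wedge p})\xrightarrow{\Omega^\infty h'}\Omega^\infty L,$$
since the two maps have the same $p$-th Snaith component. The first arrow is the reduced diagonal, which is naturally null after looping. Hence the looping of every map $QU_k\to\Omega^\infty L$ lies in the image of the $\mathbb Z_p$-linear map
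$$\Psi(z)=\Omega\big(\Omega^\infty(q_z\mathrm{tr}_\Delta)\circ j_p\big).$$

The group $R_{\Delta_k}$ consists of the maps $(i,v)\mapsto(i,v+iw)$ with $w\in\Delta_k$. These lie in $\Gamma$ and normalize $\Delta$, so they fix $\mathrm{tr}_\Delta$. By (S2), $\Psi$ factors through $\mathbb Z_p\otimes\mathrm{St}_k$.

An element $g\in GL_k$ acts on $U_k$ by a map of spaces, so it commutes with $j_p$. Thus $\Psi(z)\circ\Omega^{\infty+1}g=\Psi(zg)$. Since $\Psi(z)$ is a loop map, this identity extends linearly to $\mathbb Z_{(p)}[GL_k]$.

Let $r\colon U_k\to L_k$ be the retraction, so that $re_k=r$. For $f\colon\Omega^\infty L_k\to\Omega^\infty L$, choose $z$ with $\Omega(f\circ\Omega^\infty r)=\Psi(z)$. Then
$$\Omega(f\circ\Omega^\infty r)=\Psi(z)\circ\Omega^{\infty+1}e_k=\Psi(ze_k).$$
The module $\mathrm{St}_ke_k\cong\mathrm{End}_{GL_k}(\mathrm{St}_k)$ has rank one, and precomposition with $\Omega^{\infty+1}r$ is injective. So the classes $\Omega f$ form a submodule of a cyclic $\mathbb Z_p$-module, and hence a cyclic module.

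If $k=0$, then $G=\Delta$, so we may take $h'=0$. Since $\mathrm{St}_1$ has rank one, the classes $f$ themselves form a cyclic module.

It remains to identify the generators. Evaluate at $V=0$. Since $\pi_{b_{k+1}}L_{k+2}(0)=0$, Corollary 6.2 shows that $\delta_k$ maps onto $\pi_{b_{k+1}}L_{k+1}(0)=\mathbb Z/p$. A multiple of $p$ induces zero in this degree. Therefore $\delta_k$ gives a generator, and $a\delta_k$ is nonzero in this degree exactly when $a$ is a unit. ∎

*Proof of Corollary D.* (1) By Theorem C, $\Omega f_k=a\cdot\Omega\delta_k$ for some $a$. Apply Theorem C to $f_{k+1}\circ\Omega^\infty a$, obtaining a scalar $a'$. Then
$$\Omega f_{k+1}\circ\Omega f_k=a'\cdot(\Omega\delta_{k+1}\circ\Omega\delta_k),$$
which is null by Theorem B.

(2) Put $a_0=1$. Given a unit $a_k$, Theorems B and C provide a unit $a_{k+1}$ with
$$\Omega^k(f_k\circ\Omega^\infty a_k)=a_{k+1}\phi_k .$$
Rescale the identification of the $k$-th layer by $a_k$.

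Kuhn's James–Hopf maps $f_k$ are natural in $V$ ([B1, Remark 4.6.3]; [K2, Remark 1.12]). He proved that $d_{k+1}f_{k+1}+f_kd_k$ is a self-equivalence of $\Omega^\infty L_{k+1}(0)$, where the $d_k$ are the maps of the Whitehead sequence [K1, K2]. The first term vanishes on $\pi_{b_{k+1}}$ by connectivity. So $f_k(0)$ is nonzero in that degree, and (2) applies. ∎

## References

[AC] G. Arone, M. Ching, *Operads and chain rules for the calculus of functors*, Astérisque 338 (2011).

[AD] G. Arone, W. Dwyer, *Partition complexes, Tits buildings and symmetric products*, Proc. London Math. Soc. 82 (2001).

[ADL1] G. Arone, W. Dwyer, K. Lesh, *Loop structures in Taylor towers*, Algebr. Geom. Topol. 8 (2008), 173–210.

[ADL2] G. Arone, W. Dwyer, K. Lesh, *Bredon homology of partition complexes*, Doc. Math. 21 (2016); arXiv:1306.0056.

[AhK] S. Ahearn, N. Kuhn, *Product and other fine structure in polynomial resolutions of mapping spaces*, Algebr. Geom. Topol. 2 (2002), 591–647.

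[AK] G. Arone, M. Kankaanrinta, *A functorial model for iterated Snaith splitting with applications to calculus of functors*, Fields Inst. Commun. 19 (1998).

[AM] G. Arone, M. Mahowald, *The Goodwillie tower of the identity functor and the unstable periodic homotopy of spheres*, Invent. Math. 135 (1999).

[B1] M. Behrens, *The Goodwillie tower and the EHP sequence*, Mem. Amer. Math. Soc. 218 (2012). Numbering follows the September 2010 version, arXiv:1009.1125.

[B2] M. Behrens, *The Goodwillie tower for $S^1$ and Kuhn's theorem*, Algebr. Geom. Topol. 11 (2011), 2453–2475.

[BCM] M. Bendersky, E. Curtis, H. Miller, *The unstable Adams spectral sequence for generalized homology*, Topology 17 (1978).

[C] G. Carlsson, *Equivariant stable homotopy and Segal's Burnside ring conjecture*, Ann. of Math. 120 (1984).

[G] T. Goodwillie, *Calculus III: Taylor series*, Geom. Topol. 7 (2003).

[K1] N. Kuhn, *A Kahn–Priddy sequence and a conjecture of G. W. Whitehead*, Math. Proc. Cambridge Philos. Soc. 92 (1982).

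[K2] N. Kuhn, *The Whitehead conjecture, the tower of $S^1$ conjecture, and Hecke algebras of type A*, J. Topol. 8 (2015); arXiv:1308.4441.

[Ko] N. Konovalov, *Algebraic Goodwillie spectral sequence*, arXiv:2303.06240.

[Lu] J. Lurie, *Higher Algebra*, 2017.

[N] M. Nervo, *An abelian model for the Goodwillie tower of the circle*, arXiv:2609.31269.

[W] M. Weiss, *Orthogonal calculus*, Trans. Amer. Math. Soc. 347 (1995).
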